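# The Clifford torus minimizes area in its Hamiltonian isotopy class in ℂP²

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Oh's conjecture for the complex projective plane. Every Lagrangian torus Hamiltonian isotopic to the Clifford torus in $\mathbb{CP}^2$ has at least the area of the Clifford torus, with equality only for its unitary images. The same holds for every monotone Lagrangian torus whose disc potential has a critical point, which includes all of Vianna's exotic tori. No symmetry, stationarity or curvature assumption is made.

## 1. Introduction

Give $\mathbb{CP}^2$ the Fubini–Study metric of holomorphic sectional curvature $4$, with Kähler form $\omega$. Complex lines have area $\pi$. The Clifford torus
$$T=\{[z_0:z_1:z_2]:\ |z_0|=|z_1|=|z_2|\}$$
has area
$$A_0=\frac{4\pi^2}{3\sqrt3}.$$
Oh [O1, O2] showed that the Clifford torus in $\mathbb{CP}^n$ is stable under Hamiltonian deformations. He conjectured that it minimizes volume in its whole Hamiltonian isotopy class. For $n=1$ this is the isoperimetric inequality on the sphere.

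### Previous results

The best lower bound we know of on the whole Hamiltonian isotopy class of $T$ is Goldstein's [G]:
$$\operatorname{Area}(L)\ge \frac3\pi A_0\approx 0.955\,A_0 .$$
He combines Cho's computation of Floer homology [C] with integral geometry. That method is sharp for $\mathbb{RP}^n\subset\mathbb{CP}^n$ (Kleiner–Oh [O1]) and for the product of equators in $S^2\times S^2$ (Iriyeh–Ono–Sakai [IOS]). It is not sharp for $T$, because $T$ meets a random unitary image of itself in $4\pi^2/9$ points on average, while Floer theory guarantees only four.

Viterbo [Vit] proved general non-sharp volume bounds. Iriyeh–Ono [IO] showed that for $n\ge3$ almost all toric fibres in $\mathbb{CP}^n$ are not Hamiltonian volume minimizing.

Two recent results concern the same torus. Wang–Xie–Zhao [WXZ] proved that $\int_L(2+|H|^2)\ge 2A_0$ for Lagrangian tori, where $H$ is half the trace of the second fundamental form. Luo–Ma–Yin [LMY] proved that every embedded minimal Lagrangian torus is congruent to $T$. Neither gives the sharp area bound for a non-minimal torus.

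### New results

**Theorem 1.** *If $L\subset\mathbb{CP}^2$ is Hamiltonian isotopic to $T$, then $\operatorname{Area}(L)\ge A_0$. Equality holds if and only if $L=gT$ for some $g\in U(3)$.*

The disc potential of $T$ is $X+Y+(XY)^{-1}$ [C], which has the critical point $(1,1)$. The potential is invariant under Hamiltonian isotopy, so Theorem 1 is a special case of the following.

**Theorem 2.** *Let $L\subset\mathbb{CP}^2$ be a smooth embedded monotone Lagrangian torus whose disc potential has a critical point in $(\mathbb C^*)^2$. Then $\operatorname{Area}(L)\ge A_0$, with equality if and only if $L=gT$ for some $g\in U(3)$.*

Theorem 2 covers the infinitely many Hamiltonian isotopy classes constructed by Vianna [Via]. By [PT], their potentials arise from that of $T$ through changes of lattice basis and substitutions $(X,Y)\mapsto(X,Y(1+X)^{\pm1})$. These are diffeomorphisms of the positive quadrant, so a critical point persists.

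We make no claim about $\mathbb{CP}^n$ for $n\geq 3$, or about Oh's companion conjecture in $\mathbb C^2$.

### Method

Chen and Warren [CW] study volume within a Hamiltonian isotopy class by replacing the moving Lagrangian with a scalar potential, whose time derivative is the Hamiltonian of the motion. Our first step resembles this idea, but does not use their parabolic theory. Their potential is defined only while the Lagrangian is a graph in a Weinstein neighbourhood. Its critical values, however, have a well-known global substitute: the actions of intersection points. We differentiate these along the Hamiltonian motions given by $SU(3)$ and average over the group. This upgrades Goldstein's bound to a matrix inequality for the barycentre of $L$ (Section 3).

Next we uniformize $L$. If the shortest class of the flat torus has nontrivial Hopf holonomy, Loewner's systolic argument (see [Pu]) gives exactly the bound $A_0$. The main work is to exclude trivial holonomy when $\operatorname{Area}(L)\le A_0$. Under this area bound many complex lines miss $L$ (Section 4). A holomorphic disc forces a definite proportion of them to link the short class. This contradicts an estimate for mean square linking numbers in the spirit of Banchoff–Pohl [BP] (Sections 5 and 6).

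## 2. Preliminaries

Throughout, $L$ is as in Theorem 2 and $A=\operatorname{Area}(L)$.

Write $\langle z,v\rangle=v^*z$ on $\mathbb C^3$, and represent points of $\mathbb{CP}^2$ by unit vectors. For a Hermitian matrix $B$, put $\|B\|^2=\operatorname{tr}B^2$. The operator norm is written $\|B\|_{\rm op}$. Inequalities between Hermitian matrices are inequalities of quadratic forms.

### 2.1. Cited results

Monotonicity means that $\omega=\frac\pi6\mu$ on $\pi_2(\mathbb{CP}^2,L)$, where $\mu$ is the Maslov index. Since $L$ is orientable, $\mu$ is even. Discs of Maslov index two have area $\pi/3$.

**(F1) The disc potential** [C, Au, BC]. This is the Laurent polynomial
$$W(\rho)=\sum_{\delta\in H_1(L;\mathbb Z)} n_\delta\,\rho(\delta),\qquad \rho\in\operatorname{Hom}(H_1(L;\mathbb Z),\mathbb C^*).$$
Here $n_\delta$ counts the pseudoholomorphic discs of Maslov index two with boundary class $\delta$ through a generic point of $L$. The count does not depend on the generic compatible almost complex structure. These discs have the least positive area, so they cannot bubble. Hence, if $n_\delta\neq0$, Gromov compactness gives a disc of area $\pi/3$ and boundary class $\delta$ that is holomorphic for the standard complex structure.

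**(F2) Critical points.** Fix a critical point $\rho$ of $W$. The Floer homology of $L$ with local system $\rho$ is $H_*(L;\mathbb C)\otimes\mathbb C[\tau^{\pm1}]$, where $\deg\tau=-2$ [BC, Prop. 3.3.1]. In particular it has dimension two in each degree. Moreover $W(\rho)$ is an eigenvalue of quantum multiplication by $c_1(\mathbb{CP}^2)$ ([Au, §6], [Sh, §2]), so $W(\rho)\ne0$. For Theorem 1, $\rho$ is trivial and $W(\rho)=3$.

**(F3) Spectral invariants** ([LZ]; see also [Z] for local coefficients). Let $K$ be a Hamiltonian whose time-one map $\phi$ satisfies $\phi(L)\pitchfork L$. The Floer complex is generated by Hamiltonian chords from $L$ to $L$ with cappings, where cappings of equal area are identified. It is filtered by the action $\int K\,dt-\int\omega$.

For a nonzero Floer class $\alpha$, the number $\ell(\alpha;K)$ is the minimum, over cycles representing $\alpha$, of the largest action of a generator in the cycle. It extends to all Hamiltonians and satisfies
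$$|\ell(\alpha;K)-\ell(\alpha;K')|\le\int\max|K_t-K'_t|\,dt .$$
For mean-zero $K$ it depends only on the homotopy class of the Hamiltonian path with fixed endpoints.

**(F4) The kinematic formula** ([H]; see also [G]). For Lagrangian surfaces $L_1,L_2\subset\mathbb{CP}^2$, a continuous function $h$, and Haar probability measure on $SU(3)$,
$$\int_{SU(3)}\ \sum_{z\in L_1\cap g^{-1}L_2}h(z)\,dg=\frac{3}{4\pi^2}\operatorname{Area}(L_2)\int_{L_1}h\,dA .$$
The weighted form follows by applying the usual formula to small pieces of $L_1$. The constant is fixed by the fact that two generic unitary images of $\mathbb{RP}^2$, each of area $2\pi$, meet in three points.

### 2.2. The horizontal lift

The Hopf connection $\operatorname{Im}\langle dz,z\rangle$ on $S^5$ has curvature $2\omega$, so it is flat over $L$. The universal cover of $L$ therefore has a lift $\psi:\widetilde L\to S^5$ with
$$\langle d\psi,\psi\rangle=0 .$$
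A deck transformation $\delta$ multiplies $\psi$ by a unit complex number $\chi(\delta)$, its *holonomy*.

If $\xi_1,\xi_2$ are the images under $d\psi$ of an orthonormal tangent basis, the Lagrangian condition shows that
$$(\psi,\xi_1,\xi_2)\ \text{is a unitary basis of }\mathbb C^3. \tag{1}$$

For a disc $D$ with boundary on $L$, Stokes' theorem gives $\chi(\partial D)=\exp(-2i\int_D\omega)$. Thus $\chi$ takes values in the cube roots of unity, and it equals $e^{-2\pi i/3}$ on the boundary of every disc of Maslov index two. Such discs exist because $W\not\equiv0$. So $\chi$ is nontrivial.

**Lemma 3.** *A smooth immersed loop in $L$ with nontrivial holonomy has length at least $2\pi\sqrt2/3$.*

*Proof.* Parametrize the horizontal lift $c$ with constant speed. Reversing the direction if necessary, we have $c(s+2\pi)=e^{2\pi i/3}c(s)$. Write
$$c(s)=\sum_{\nu\in\frac13+\mathbb Z}c_\nu e^{i\nu s}.$$
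Then $\sum|c_\nu|^2=1$, and horizontality gives $\sum\nu|c_\nu|^2=0$. Hence
$$\Big(\frac{\text{length}}{2\pi}\Big)^2-\frac29=\sum_\nu\Big(\nu-\frac13\Big)\Big(\nu+\frac23\Big)|c_\nu|^2\ge0. \tag{2}$$
This proves the lemma. Equality holds only if the frequencies that occur lie in $\{\frac13,-\frac23\}$. ∎

## 3. The barycentre inequality

**Proposition 4.** *We have*
$$\int_L zz^*\,dA\ \ge\ \frac{16\pi^2}{9A}\,I .$$

Taking the trace recovers Goldstein's bound.

*Proof.* Fix a unit vector $n$. The mean-zero function $h(z)=|\langle z,n\rangle|^2-\frac13$ generates a one-parameter subgroup $\exp(sX)$ of $SU(3)$. For a function $c$ on $SU(3)$, write $\partial_Xc(g)=\frac{d}{ds}\big|_{s=0}c(g\exp(sX))$.

Since $SU(3)$ is simply connected, each $g$ determines a homotopy class of Hamiltonian paths. So $\ell(\alpha;g)$ is defined, using mean-zero Hamiltonians. For $r=0,1$, let $c_r^-(g)$ and $c_r^+(g)$ be the infimum and supremum of $\ell(\alpha;g)$ over nonzero classes $\alpha$ of degree $r$. By (F3), these four functions are Lipschitz on $SU(3)$.

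*Step 1: the four values are actions of four distinct points.* The set of $g$ with $gL\pitchfork L$ is open, and it has full measure by Sard's theorem. For such $g$, chords correspond to their initial points $z\in L\cap g^{-1}L$. The Maslov indices of discs form the group $2\mathbb Z$. Hence each $z$ gives exactly one generator whose degree is $0$ or $1$. Call its action $a_z(g)$.

Each of $c_r^\pm(g)$ is the action of a generator of degree $r$. If $c_r^-(g)<c_r^+(g)$, these generators are distinct.

Suppose instead that both values equal $a$. By (F2), there are two cycles of degree $r$ and action at most $a$ that represent independent classes. If only one generator of degree $r$ had action $a$, a nontrivial linear combination of the two cycles would omit it. This would give a nonzero class with $\ell<a$, which is impossible. So at least two generators of degree $r$ have action $a$.

In all cases there are four distinct points $z_r^\pm\in L\cap g^{-1}L$ with $c_r^\pm(g)=a_{z_r^\pm}(g)$.

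*Step 2: the derivative of an action is the Hamiltonian.* Near a transverse $g$, the intersection points and their actions vary smoothly. A path to $g\exp(sX)$ is obtained by first running the Hamiltonian $sh$ for unit time and then a fixed Hamiltonian for $g$.

Chords are critical points of the action functional. So only the explicit dependence of the Hamiltonian on $s$ contributes to the derivative of the action, and
$$\partial_Xa_z(g)=h(z).$$

*Step 3: averaging.* Two Lipschitz functions have the same differential almost everywhere on the set where they agree. Apply this to $c_r^\pm$ and the finitely many branches $a_z$, on each member of a countable open cover of the transverse set. For almost every $g$ we obtain $\partial_Xc_r^\pm(g)=h(z_r^\pm)$, and therefore
$$\sum_{z\in L\cap g^{-1}L}|\langle z,n\rangle|^2\ \ge\ \frac43+\sum_{r,\pm}\partial_Xc_r^\pm(g).$$
The derivatives integrate to zero, by invariance of Haar measure. Now (F4) gives
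$$\frac{3A}{4\pi^2}\int_L|\langle z,n\rangle|^2dA\ge\frac43 .$$
Since $n$ was arbitrary, the proposition follows. ∎

In particular, if $A\le A_0$, then
$$\int_Lzz^*dA\ge\frac4{\sqrt3}\,I,\qquad \frac1A\int_Lzz^*dA\ge\frac3{\pi^2}\,I . \tag{3}$$

## 4. Complex lines that miss $L$

Let $v$ be uniformly distributed on $S^5$, with probability $\mathbb P$ and expectation $\mathbb E$. Put
$$\Lambda_v=\{[z]:\langle z,v\rangle=0\},\qquad f_v=\langle\psi,v\rangle,\qquad U=\{v:\Lambda_v\cap L=\emptyset\}.$$
The function $|f_v|$ and the form $df_v/f_v$ descend to $L$. By Sard's theorem, $\Lambda_v$ is transverse to $L$ for almost every $v$.

**Lemma 5.** *If $A\le A_0$, then*
$$\mathbb P(U)>0.3954,\qquad \mathbb E[1_U\,vv^*]\ge\frac{0.368}{3}\,I .$$

*Proof.* Let $N(v)=\#(L\cap\Lambda_v)$. We first establish the Crofton formula
$$\mathbb E[N\,vv^*]=\frac1{4\pi}\int_L(I-zz^*)\,dA. \tag{4}$$

Write $v=V/|V|$, where $V$ is a standard complex Gaussian vector. By (1), at each point of $L$ the value $f_V$ and its two orthonormal derivatives $\eta_1,\eta_2$ are independent standard complex Gaussians. The density of $f_V$ at zero is $1/\pi$.

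Put $\eta_\pm=(\eta_1\pm i\eta_2)/\sqrt2$. The absolute Jacobian of $f_V$ is
$$J=\tfrac12\big||\eta_+|^2-|\eta_-|^2\big|.$$
The variables $|\eta_\pm|^2$ are independent exponentials of mean one, so $\mathbb EJ=\frac12$.

Conditioned on $f_V=0$ at $z$, the vector $V$ is a standard Gaussian in $z^\perp$. The weight $J$ is invariant under changing the phases of $\eta_\pm$ and under exchanging them. Hence
$$\mathbb E[J\,vv^*\mid f_V=0]=\tfrac14(I-zz^*).$$
The coarea (Kac–Rice) formula now gives (4).

Since $\int_L\omega=0$, the intersection number of $L$ with a line is zero. So $N\ge2$ almost everywhere outside $U$. As $\mathbb E[vv^*]=I/3$, we obtain
$$\mathbb E[1_Uvv^*]\ \ge\ \frac13I-\frac1{8\pi}\int_L(I-zz^*)\,dA .$$
Taking the trace gives
$$\mathbb P(U)\ge1-\frac{A_0}{4\pi}=1-\frac{\pi}{3\sqrt3}>0.3954.$$
Using (3) instead gives $\mathbb E[1_Uvv^*]\ge\beta I$, where
$$3\beta=1-\frac{\pi}{2\sqrt3}+\frac{\sqrt3}{2\pi}=0.3687\ldots$$
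∎

For $v\in U$, let $k_v\in H^1(L;\mathbb R)$ be the class of the closed form $\frac1{2\pi}d\arg f_v$. It satisfies $e^{2\pi ik_v(\delta)}=\chi(\delta)$.

**Lemma 6.** *Let $(\delta,\gamma)$ be a basis of $H_1(L;\mathbb Z)$ with $\chi(\gamma)=1$, and set*
$$U_0=\{v\in U:k_v(\gamma)=0\}.$$
*Then $\mathbb P(U_0)\le\frac13$. On $U_0$, the number $k_v(\delta)$ has constant sign and absolute value at least $\frac13$.*

*Proof.* Since $\chi$ is nontrivial, $\chi(\delta)\ne1$. So $|k_v(\delta)|\ge\frac13$ on $U$.

Consider the classes $m\delta+m'\gamma$ that occur in $W$. All have holonomy $e^{-2\pi i/3}$. Their coefficients $m$ are therefore congruent to one another, and nonzero, modulo $3$. If all had $|m|=1$, they would all be equal. Then $W$ would be homogeneous of degree $\pm1$ in the variable $\rho(\delta)$, so it would vanish at every critical point. This contradicts (F2).

By (F1) there is thus a holomorphic disc $D$ of area $\pi/3$ with boundary class $m\delta+m'\gamma$ and $|m|\ge2$.

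When $\Lambda_v$ misses $\partial D$, as it does for almost every $v$, let $n(v)$ be the intersection number of $D$ with $\Lambda_v$. It is nonnegative because $D$ is holomorphic. Choose a lift $Z:D\to S^5$. Along the boundary, $\psi=e^{i\theta}Z$, and $\theta$ changes by $-2\int_D\omega=-2\pi/3$. The argument principle for $\langle Z,v\rangle$ gives
$$n(v)=\frac13+\frac1{2\pi}\int_{\partial D}d\arg f_v. \tag{5}$$

If $\xi\perp z$, then $\langle\xi,v\rangle/\langle z,v\rangle$ is integrable, and it has mean zero by phase symmetry. Since $d\psi\perp\psi$, formula (5) gives $\mathbb En=\frac13$.

For $v\in U_0$, formula (5) reads $n(v)=\frac13+mk_v(\delta)$. Here $n(v)\ge0$ and $|mk_v(\delta)|\ge\frac23$. Hence $mk_v(\delta)\geq\frac23$ and $n(v)\ge1$. This proves the claim about the sign, and it gives $\mathbb P(U_0)\le\mathbb En=\frac13$. ∎

## 5. An inequality for mean winding numbers

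By uniformization, write $L=\mathbb R^2/\Gamma$ with induced metric $\lambda^2(dx^2+dy^2)$. Scale the flat metric so that it also has area $A$. Let $\operatorname{av}$ denote the average for the flat measure, on $L$ or on $L\times L$. Then
$$\operatorname{av}\lambda^2=1,\qquad \bar\lambda:=\operatorname{av}\lambda\le1.$$

Identify $\Gamma$ with $H_1(L;\mathbb Z)$. Averaging Lemma 3 over parallel straight loops gives
$$|\delta|^2\,\bar\lambda^2\ge\frac{8\pi^2}9\qquad\text{for all }\delta\in\Gamma\text{ with }\chi(\delta)\ne1. \tag{6}$$

Define two positive semidefinite matrices of trace one:
$$R=\operatorname{av}(\lambda^2\psi\psi^*)=\frac1A\int_Lzz^*dA,\qquad S=\operatorname{av}(\psi\psi^*).$$
For a unit vector $n$ we have $0\le|f_n|^2\le1$, and $\operatorname{av}(1-\lambda^2)=0$. Hence
$$n^*(S-R)n\le\tfrac12\operatorname{av}|1-\lambda^2|\le\tfrac12\big(\operatorname{av}(1-\lambda)^2\big)^{1/2}\big(\operatorname{av}(1+\lambda)^2\big)^{1/2}.$$
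The right side equals $(1-\bar\lambda^2)^{1/2}$, so
$$\|S\|_{\rm op}\le\|R\|_{\rm op}+\sqrt{1-\bar\lambda^2}. \tag{7}$$

For $j\in\{x,y\}$, write $\psi_j=\partial_j\psi$ and define
$$w_j(v)=-i\operatorname{av}\frac{\partial_jf_v}{f_v},\qquad M_j=-i\operatorname{av}(\psi_j\psi^*),\qquad \mathcal E_j=\mathbb E\,w_j^2-\|M_j\|^2 .$$
The matrix $M_j$ is Hermitian because $\operatorname{av}\partial_j(\psi\psi^*)=0$. It is traceless because $\psi$ is horizontal.

For almost every $v$, the zeros of $f_v$ are nondegenerate. Then $\log|f_v|\in W^{1,1}(L)$, so $\operatorname{av}\partial_j\log|f_v|=0$ and $w_j(v)$ is real. For $v\in U$, the constant form $w_x\,dx+w_y\,dy$ represents the class $2\pi k_v$.

**Proposition 7.** *The functions $w_j$ are square integrable, $\mathcal E_j\ge0$, and*
$$\mathcal E_x+\mathcal E_y\le\operatorname{tr}(RS). \tag{8}$$
*Moreover, let $\Omega\subset S^5$ be measurable, with $u=\mathbb P(\Omega)$ and $B=\mathbb E[1_\Omega(vv^*-I/3)]$. Then*
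$$\big(\mathbb E[w_j1_\Omega]\big)^2\le\mathcal E_j\,\big(u(1-u)+36\|B\|^2\big). \tag{9}$$

*Proof.* Let $z,z'$ be unit vectors. Put $\kappa=\langle z,z'\rangle$ and $t=|\kappa|^2$, and assume $t<1$. Write $f=\langle z,v\rangle$ and $f'=\langle z',v\rangle$.

*Step 1: integrability.* We claim that
$$\mathbb E\frac1{|f||f'|}\le\frac{C}{\sqrt{1-t}}.$$
By homogeneity it suffices to check this for Gaussian $v$. Given $f$, the variable $f'$ is then a translate of a complex Gaussian of variance $1-t$. So $\mathbb E[\,|f'|^{-1}\mid f]\le C(1-t)^{-1/2}$. Also $\mathbb E|f|^{-1}<\infty$, and the claim follows.

The quantity $\sqrt{1-t}$ is the sine of the distance from $[z]$ to $[z']$. Its reciprocal is integrable on $L\times L$, since $L$ is a compact embedded surface. This proves $w_j\in L^2$ and justifies the uses of Fubini's theorem below.

*Step 2: a two-point identity.* For $\xi\perp z$ and $\xi'\perp z'$, we claim that
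$$\mathbb E\,\frac{\langle\xi,v\rangle\langle\xi',v\rangle}{ff'}=\frac{\langle\xi,z'\rangle\langle\xi',z\rangle}{1-t}. \tag{10}$$
Decompose
$$\xi=\frac{\langle\xi,z'\rangle}{1-t}(z'-\bar\kappa z)+\xi_\perp,\qquad \xi'=\frac{\langle\xi',z\rangle}{1-t}(z-\kappa z')+\xi'_\perp,$$
where $\xi_\perp$ and $\xi'_\perp$ are orthogonal to both $z$ and $z'$. Terms containing $\xi_\perp$ or $\xi'_\perp$ have mean zero, as one sees by rotating the phase of the component of $v$ orthogonal to $z,z'$.

Phase symmetry also gives $\mathbb E[f'/f]=\bar\kappa$ and $\mathbb E[f/f']=\kappa$. Therefore
$$\mathbb E\big[(f'/f-\bar\kappa)(f/f'-\kappa)\big]=1-t,$$
which proves (10).

*Step 3: proof of (8).* Let primes denote evaluation at a second point of $L$, and put
$$t=|\langle\psi,\psi'\rangle|^2,\qquad G_j=-\langle\psi_j,\psi'\rangle\langle\psi_j',\psi\rangle .$$
These are functions on $L\times L$. By (10), and by expanding $\operatorname{tr}M_j^2$,
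$$\mathbb Ew_j^2=\operatorname{av}\frac{G_j}{1-t},\qquad \|M_j\|^2=\operatorname{av}G_j .$$
By (1),
$$\sum_j|\langle\psi_j,\psi'\rangle|^2=\lambda^2(1-t),$$
and the same holds with the two points exchanged. Cauchy–Schwarz gives $|G_x+G_y|\le\lambda\lambda'(1-t)$. Consequently
$$\mathcal E_x+\mathcal E_y=\operatorname{av}\frac{t\,(G_x+G_y)}{1-t}\le\operatorname{av}(\lambda\lambda't)\le\operatorname{av}\Big(\frac{\lambda^2+\lambda'^2}{2}\,t\Big)=\operatorname{tr}(RS).$$

*Step 4: proof of (9).* Let $\mathcal H$ be the space of functions $v^*Cv$ with $C$ traceless Hermitian. These functions have mean zero. For such matrices $C,C'$, and for $\xi\perp z$,
$$\mathbb E[(v^*Cv)(v^*C'v)]=\frac{\operatorname{tr}(CC')}{12},\qquad \mathbb E\Big[\frac{\langle\xi,v\rangle}{\langle z,v\rangle}\,vv^*\Big]=\frac{\xi z^*}{3}.$$
The first is the standard fourth moment formula on $S^5$. For the second, take $z$ and $\xi$ to be the first two coordinate vectors. By phase symmetry, only the $(2,1)$ entry of $(\bar v_2/\bar v_1)vv^*$ has nonzero mean, and that entry is $|v_2|^2$.

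Thus $\mathbb Ew_j=0$ and $\mathbb E[w_jvv^*]=M_j/3$. We get orthogonal decompositions
$$w_j=4\,v^*M_jv+r_j,\qquad 1_\Omega=u+12\,v^*Bv+r,$$
where $r_j$ and $r$ are orthogonal to the constants and to $\mathcal H$. Taking norms,
$$\mathcal E_j=\tfrac13\|M_j\|^2+\mathbb Er_j^2\ge0,\qquad \mathbb Er^2=u(1-u)-12\|B\|^2 .$$
Finally, $\mathbb E[w_j1_\Omega]=4\operatorname{tr}(M_jB)+\mathbb E[r_jr]$. By Cauchy–Schwarz, its square is at most $\mathcal E_j\,(48\|B\|^2+\mathbb Er^2)$. This is (9). ∎

## 6. Shortest classes have nontrivial holonomy

**Proposition 8.** *If $A\le A_0$, then every shortest nonzero vector $\gamma\in\Gamma$ has $\chi(\gamma)\ne1$.*

*Proof.* Rotate the coordinates so that $\gamma=(0,b)$ with $b>0$. Complete $\gamma$ to a basis by $\delta=(a,b')$, where $a>0$ and $|b'|\le b/2$. Then $ab=A$. Since $|\delta|\ge b$, we have $a\ge\sqrt3\,b/2$, so
$$b^2\le\frac{2A}{\sqrt3}\le\frac{8\pi^2}{9}. \tag{11}$$
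Put $q=b^2/(4\pi^2)$. Then
$$0<q\le\frac29,\qquad a^2=\frac{A^2}{b^2}\le\frac{4\pi^2}{27q}. \tag{12}$$

Suppose, for a contradiction, that $\chi(\gamma)=1$. Let $U_0$ be as in Lemma 6. Put $U_1=U\setminus U_0$ and $u_i=\mathbb P(U_i)$. Lemmas 5 and 6 give $u_0+u_1>0.3954$ and $u_0\le\frac13$. We may therefore write
$$u_1=0.062+d,\qquad d\ge0,\qquad 0.333-d\le u_0\le\tfrac13. \tag{13}$$
We will show that (8) fails.

**Step 1: a lower bound for $\mathcal E_y$.** On $U_1$, the number $k_v(\gamma)$ is a nonzero integer. So $w_y^2\ge(2\pi/b)^2=1/q$ there.

Since $\chi(\gamma)=1$, the lift $\psi$ is $b$-periodic in $y$. Write
$$\psi=\sum_{m\in\mathbb Z}c_m(x)e^{imy/\sqrt q},\qquad C_m=\frac1a\int_0^ac_mc_m^*\,dx\ge0.$$
The rectangle $[0,a]\times[0,b]$ is a fundamental domain, so $M_y=M_+-M_-$ with
$$M_\pm=\frac1{\sqrt q}\sum_{\pm m>0}|m|\,C_m\ge0 .$$
The identity $\operatorname{av}|\psi_y|^2=1$ says that $\sum m^2\operatorname{tr}C_m=q$. Since $|m|\le m^2$ and $M_y$ is traceless,
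$$\operatorname{tr}M_+=\operatorname{tr}M_-\le\frac{\sqrt q}2 .$$
As $\operatorname{tr}(M_+M_-)\ge0$, it follows that $\|M_y\|^2\le\|M_+\|^2+\|M_-\|^2\le q/2$. Therefore
$$\mathcal E_y\ge\frac{0.062+d}{q}-\frac q2. \tag{14}$$

**Step 2: a lower bound for $\mathcal E_x$.** On $U_0$ we have $w_y=0$ and $w_x=2\pi k_v(\delta)/a$. By Lemma 6 and (12), $w_x$ has constant sign on $U_0$, and $w_x^2\ge3q$ there. So (9) gives
$$3q\,u_0^2\le\mathcal E_x\big(u_0(1-u_0)+36\|B\|^2\big),\qquad B=\mathbb E[1_{U_0}(vv^*-I/3)]. \tag{15}$$

To bound $B$, put
$$P=\mathbb E[1_Uvv^*]-\frac{0.368}3I,\qquad Q=\mathbb E[1_{U_1}vv^*].$$
Both matrices are positive semidefinite, the first by Lemma 5. Their traces are
$$s:=\operatorname{tr}P=u_0+u_1-0.368\le0.028+d,\qquad \operatorname{tr}Q=u_1.$$
The matrix $B$ is the traceless part of $P-Q$. Hence
$$\|B\|^2=\|P-Q\|^2-\frac{(s-u_1)^2}3\le s^2+u_1^2-\frac{(s-u_1)^2}{3}=\frac23\,(s^2+su_1+u_1^2).$$
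Using (13), we find
$$u_0(1-u_0)+36\|B\|^2\le\frac29+24\,(0.006364+0.27d+3d^2)\le\Delta,$$
where $\Delta=0.375+6.48d+72d^2$.

Now consider the exact identity
$$(0.333-d)^2-(0.295-6.75d)\,\Delta=0.000264-0.04635\,d+23.5\,d^2+486\,d^3 .$$
Its right side is positive for $d\ge0$, because $0.04635^2<4\cdot23.5\cdot0.000264$.

If $d\le0.333$, then $u_0^2\ge(0.333-d)^2$, and (15) yields
$$\mathcal E_x\ge3q\,(0.295-6.75d). \tag{16}$$
If $d>0.333$, then (16) also holds, because its right side is negative.

Add (14) and (16). The coefficient of $d$ in the sum is $\frac1q-\frac{81q}4$, which is nonnegative because $q\le\frac29$. Thus
$$\mathcal E_x+\mathcal E_y\ \ge\ \Phi(q):=\frac{0.062}q+0.385\,q. \tag{17}$$
The function $\Phi$ is decreasing on $(0,\frac29]$.

**Step 3: an upper bound for $\operatorname{tr}(RS)$.** Since $3/\pi^2>0.303$, (3) shows that $R-0.303\,I$ is positive semidefinite. Its trace is $0.091$. Therefore
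$$\|R\|_{\rm op}\le0.394,\qquad \operatorname{tr}(RS)\le0.303+0.091\,\|S\|_{\rm op}. \tag{18}$$

We have $\chi(\delta)\ne1$. By (12),
$$|\delta|^2\le a^2+\frac{b^2}4\le4\pi^2\Big(\frac1{27q}+\frac q4\Big).$$
So (6) gives
$$\bar\lambda^2\ge\frac{24q}{4+27q^2}.$$
The right side is increasing on $(0,\frac29]$. It exceeds $0.916$ at $q=0.19$, and it exceeds $0.970$ at $q=0.21$. By (7) and (18),
$$\|S\|_{\rm op}\le0.69\ \text{ if } q\ge0.19,\qquad \|S\|_{\rm op}\le0.57\ \text{ if } q\ge0.21 .$$
In all cases $\|S\|_{\rm op}\le1$.

**Step 4: comparison.** On each interval below, evaluate $\Phi$ at the right endpoint and apply (18).

| Range of $q$ | $\Phi(q)$ is at least | $\operatorname{tr}(RS)$ is at most |
|---|---|---|
| $0<q\le0.19$ | $0.399$ | $0.394$ |
| $0.19\le q\le0.21$ | $0.376$ | $0.366$ |
| $0.21\le q\le2/9$ | $0.364$ | $0.355$ |

In every case (17) gives $\mathcal E_x+\mathcal E_y>\operatorname{tr}(RS)$. This contradicts (8). ∎

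## 7. Proof of Theorem 2

It suffices to show that $A\le A_0$ forces $L$ to be a unitary image of $T$.

Assume $A\le A_0$, and let $\gamma$ be a shortest nonzero vector of $\Gamma$. By Proposition 8, $\chi(\gamma)\neq1$. Then (6) and (11) give
$$\frac{8\pi^2}9\le|\gamma|^2\bar\lambda^2\le|\gamma|^2\le\frac{2A}{\sqrt3}\le\frac{8\pi^2}9 .$$
Equality holds throughout. Hence $A=A_0$, $\lambda\equiv1$, and $\Gamma$ is hexagonal.

Choose shortest vectors $\gamma_1,\gamma_2,\gamma_3$ with sum zero. By Proposition 8, their holonomies are nontrivial cube roots of unity. Their product is $1$, so they are equal. After changing all three signs if necessary, $\chi(\gamma_j)=e^{2\pi i/3}$ for each $j$.

Expand
$$\psi(p)=\sum_kc_k\,e^{2\pi ik(p)},$$
where $k$ runs over the linear functionals on $\mathbb R^2$ with $k(\gamma_j)\in\frac13+\mathbb Z$ for all $j$. Every straight loop in the class $\gamma_j$ has constant speed and length $2\pi\sqrt2/3$. By the equality case of (2), $c_k\ne0$ implies $k(\gamma_j)\in\{\frac13,-\frac23\}$ for each $j$.

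These three values sum to zero, so exactly one of them is $-\frac23$. Let $k_j$ be the functional taking that value on $\gamma_j$. Then
$$\psi=c_1e^{2\pi ik_1}+c_2e^{2\pi ik_2}+c_3e^{2\pi ik_3}.$$

The six differences $k_i-k_j$ with $i\ne j$ are distinct and nonzero. So $|\psi|\equiv1$ forces $c_1,c_2,c_3$ to be mutually orthogonal, with $\sum|c_j|^2=1$. Horizontality gives $\sum_i|c_i|^2k_i=0$. Evaluating this on $\gamma_j$ gives $|c_j|^2=\frac13$.

Finally, $k_1-k_3$ and $k_2-k_3$ are linearly independent. Hence $L$ is exactly the Clifford torus of the unitary basis $(\sqrt3c_1,\sqrt3c_2,\sqrt3c_3)$. This proves Theorem 2, and with it Theorem 1. ∎

### A consequence for the Chen–Warren flow

Let $L_t$, $0\le t<t_*$, be an embedded solution of the flow $\partial_tF=J\nabla\operatorname{div}(J\vec H)$ of [CW]. Here $J$ is the complex structure and $\vec H$ is the trace of the second fundamental form. Suppose $L_0$ is a torus as in Theorem 2.

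By [CW, §2], the tori $L_t$ are Hamiltonian isotopic to one another, and their area decreases at the rate $\int(\operatorname{div}J\vec H)^2$. Theorem 2 therefore gives
$$\int_0^{t_*}\!\!\int_{L_t}(\operatorname{div}J\vec H)^2\,dA\,dt\ \le\ \operatorname{Area}(L_0)-\frac{4\pi^2}{3\sqrt3}.$$

## References

[Au] D. Auroux, *Mirror symmetry and T-duality in the complement of an anticanonical divisor*, J. Gökova Geom. Topol. 1 (2007).

[BP] T. Banchoff and W. Pohl, *A generalization of the isoperimetric inequality*, J. Differential Geom. 6 (1971).

[BC] P. Biran and O. Cornea, *Lagrangian topology and enumerative geometry*, Geom. Topol. 16 (2012).

[CW] J. Chen and M. Warren, *A geometric flow towards Hamiltonian stationary submanifolds*, arXiv:2403.13997.

[C] C.-H. Cho, *Holomorphic discs, spin structures, and Floer cohomology of the Clifford torus*, Int. Math. Res. Not. (2004).

[G] E. Goldstein, *Some estimates related to Oh's conjecture for the Clifford tori in $\mathbb{CP}^n$*, arXiv:math/0311460.

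[H] R. Howard, *The kinematic formula in Riemannian homogeneous spaces*, Mem. Amer. Math. Soc. 106 (1993).

[IO] H. Iriyeh and H. Ono, *Almost all Lagrangian torus orbits in $\mathbb{CP}^n$ are not Hamiltonian volume minimizing*, arXiv:1512.01940.

[IOS] H. Iriyeh, H. Ono and T. Sakai, *Integral geometry and Hamiltonian volume minimizing property of a totally geodesic Lagrangian torus in $S^2\times S^2$*, arXiv:math/0310432.

[LZ] R. Leclercq and F. Zapolsky, *Spectral invariants for monotone Lagrangians*, J. Topol. Anal. 10 (2018); arXiv:1505.07430.

[LMY] Y. Luo, H. Ma and J. Yin, *Uniqueness of embedded minimal Lagrangian tori in $\mathbb{CP}^2$*, arXiv:2609.18749.

[O1] Y.-G. Oh, *Second variation and stabilities of minimal Lagrangian submanifolds in Kähler manifolds*, Invent. Math. 101 (1990).

[O2] Y.-G. Oh, *Volume minimization of Lagrangian submanifolds under Hamiltonian deformations*, Math. Z. 212 (1993).

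[PT] J. Pascaleff and D. Tonkonog, *The wall-crossing formula and Lagrangian mutations*, Adv. Math. 361 (2020); arXiv:1711.03209.

[Pu] P. M. Pu, *Some inequalities in certain nonorientable Riemannian manifolds*, Pacific J. Math. 2 (1952).

[Sh] N. Sheridan, *On the Fukaya category of a Fano hypersurface in projective space*, Publ. Math. IHÉS 124 (2016).

[Via] R. Vianna, *Infinitely many exotic monotone Lagrangian tori in $\mathbb{CP}^2$*, J. Topol. 9 (2016).

[Vit] C. Viterbo, *Metric and isoperimetric problems in symplectic geometry*, J. Amer. Math. Soc. 13 (2000).

[WXZ] P. Wang, Z. Xie and C. Zhao, *A proof of the Willmore-type conjecture in $\mathbb{CP}^2$*, arXiv:2609.26721.

[Z] F. Zapolsky, *The Lagrangian Floer–quantum–PSS package and canonical orientations in Floer theory*, arXiv:1507.02253.
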